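\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sol}{Sol}

\title{Gaudin Hamiltonians, Lusztig--Vogan Modules and Cells for Real Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach to every real form of a complex reductive group a family of commuting Hamiltonians, acting on a space with a basis indexed by the irreducible Harish-Chandra modules of trivial infinitesimal character. For complex groups these are the Gaudin operators of Bonnaf\'e--Rouquier. We show that the monodromy of the associated connection is the Lusztig--Vogan module in its standard basis. From this we prove that transporting eigenspaces from infinity to zero turns the action of Lusztig's asymptotic ring into the action of the Weyl group. It follows that the eigenvalues of modules with the same annihilator collide, and that the limiting eigenspaces detect annihilators and Harish-Chandra cells. For $GL_n(\CC)$ the collisions are those of the Robinson--Schensted correspondence, and for $U(p,q)$ they are those of Garfinkle's algorithm.
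\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The inhomogeneous Gaudin Hamiltonians on $\CC\mathfrak{S}_n$ have eigenvalues which, far from the origin, are labelled by permutations. Brochier, Gordon and White \cite{BGW} proved that the way these eigenvalues collide at the origin is governed by the Robinson--Schensted correspondence. This confirmed in type $A$ the conjecture of Bonnaf\'e and Rouquier \cite{BR} that Calogero--Moser cells are Kazhdan--Lusztig cells.

In representation theory, permutations label the irreducible Harish-Chandra modules of $GL_n(\CC)$ with trivial infinitesimal character, and the two tableaux record the annihilator. Every real reductive group has such a finite set $\cD$ of modules, with annihilators and a partition into cells. For $U(p,q)$, for instance, the annihilators are given by an algorithm of Garfinkle \cite{Ga,Tr}. Our aim is to construct a Gaudin model for every real group, and to show that its spectrum sees these structures.

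\subsection{}
Let $W$ be the Weyl group and $V$ its reflection representation, with the roots scaled to have length one. Three kinds of operator act on $\CC\cD$. The Cartan involutions of the parameters form a diagonal operator $\Theta$ with entries in $O(V)$. The cross action, with suitable signs, gives a representation $\sigma$ of $W$. The Cayley transforms through a root $\alpha$, again with signs, give a symmetric operator $c_\alpha$. For $x$ in the dominant chamber and $y\in V$ we put
\begin{equation}\label{eq:H}
H_y(x)=-\tfrac12\ip{\Theta x}{y}+\sum_{\alpha>0}\ip{\alpha}{y}\Big(c_\alpha+\frac{\sigma_\alpha}{\ip{\alpha}{x}}\Big).
\end{equation}

\subsection{}
We prove the following for all real forms, classical or exceptional.
\begin{itemize}
\item The operators $H_y(x)$ commute. As $x\to\infty$ their joint eigenvalues are labelled by Vogan's bigradings of the parameters. As $x\to0$ the rescaled eigenvalues tend to points in the spectrum of the Gaudin elements of $\CC W$.
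\item The monodromy of the system $\partial_y\psi=i\kappa H_y\psi$, for $\kappa$ in an arithmetic progression and in a basis normalised at infinity, is the Lusztig--Vogan module in its standard basis at $q=e^{2\pi\kappa}$.
\item An eigenvalue which starts at a Harish-Chandra module $L$ ends at a point $\lambda(\operatorname{Ann}L)$. The map $\lambda$ does not depend on the real form.
\item The limiting eigenspaces determine annihilators and cells. In particular, on a block whose parameters have distinct bigradings each module gives a line. A sum of such lines is $W$-stable precisely when the modules form a union of Harish-Chandra cells.
\end{itemize}
The last two statements come from our main theorem, Theorem \ref{main}. It says that the transport of eigenspaces intertwines Lusztig's ring $J$ with $\CC W$, through a single isomorphism that serves for all real forms.

\subsection{}
In type $A$ the map $\lambda$ is injective, so two eigenvalues collide if and only if the annihilators agree. In other types injectivity is a statement about $W$ alone, predicted by the Bonnaf\'e--Rouquier conjecture, and we do not prove it. The criteria in terms of eigenspaces do not depend on it.

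\subsection{}
The argument of \cite{BGW} rests on the crystals of \cite{HKRW}. We use instead the limit $\kappa\to\infty$. This is at once the adiabatic limit of the differential equation and the limit $q\to\infty$ of its monodromy.

The link between the asymptotics of Knizhnik--Zamolodchikov equations and crystal limits goes back to Varchenko \cite{Va}. For dynamical equations and their Stokes matrices it was developed by Xu \cite{Xu1,Xu2}. Using flatness to reduce a scattering problem to separate two-level crossings is the method of \cite{SYCPS}. Our passage from Hecke algebras to $J$ follows Lusztig's leading coefficients and Geck's use of orthogonal representations \cite{Lu,Ge}; see \cite{DP} for a related limit in the case of cactus groups. To our knowledge the operators \eqref{eq:H} have previously appeared only for complex groups, where $c_\alpha=0$.

\subsection{}
Section 2 collects what we need about real groups. In Section 3 we construct the Hamiltonians and find their limits, and in Section 4 we state the main theorem. Its three ingredients are the monodromy, the adiabatic limit and the action of $J$, which occupy Sections 5, 6 and 7. Section 8 contains the applications.

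\section{Setup}

\subsection{Parameters}
Let $G$ be a connected complex reductive group, $K$ the fixed points of an involution, and $\cB$ the flag variety. Let $V$ be the real span of the abstract root system, with an inner product invariant under all its automorphisms. We rescale the roots to have length one and write $\alpha(x)=\ip{\alpha}{x}$. The open dominant chamber is $V_+$.

Let $\cD$ be the set of pairs consisting of a $K$-orbit on $\cB$ and an irreducible equivariant local system on it. It labels the irreducible $(\mathfrak g,K)$-modules $L(\gamma)$ with trivial infinitesimal character. Everything below applies equally with $\cD$ replaced by one of its blocks.

A parameter $\gamma$ has a length $\ell(\gamma)$, the dimension of its orbit, and a Cartan involution $\theta_\gamma\in O(V)$ which permutes the roots. All the $\theta_\gamma$ lie in one coset of $W$. A root $\alpha$ is imaginary, real or complex for $\gamma$ according as $\theta_\gamma\alpha$ is $\alpha$, $-\alpha$ or neither. We put $r(\gamma)=\dim\ker(\theta_\gamma+1)$.

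Give $\CC\cD$ the orthonormal basis $e_\gamma$. We regard functions on $\cD$ as diagonal operators, and write $\Theta$ for the function $\gamma\mapsto\theta_\gamma$.

\subsection{The Lusztig--Vogan module}\label{LV}
For $v>1$ let $\mathcal H_v$ be the Hecke algebra of $W$, with $(T_s-v)(T_s+v^{-1})=0$. It is a $C^*$-algebra with $T_s^*=T_s$. Lusztig and Vogan \cite{LV,Vo3} define a module $M_v$ with basis $\cD$; their parameter is $q=v^2$ and their generator is our $vT_s$. Put $\eta=\sqrt{1-v^{-2}}$ and identify $M_v$ with $\CC\cD$ by
\[ e_\gamma=v^{-\ell(\gamma)}\eta^{-r(\gamma)}\gamma . \]
Their formulas then read as follows. For a simple reflection $s$ with root $\alpha$, the set $\cD$ is partitioned into \emph{packets} of five kinds.
\begin{enumerate}
\item[(a)] $\{\gamma\}$, with $\alpha$ compact imaginary. Here $T_s=v$.
\item[(b)] $\{\gamma\}$, with $\alpha$ real and failing the parity condition. Here $T_s=-v^{-1}$.
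\item[(c)] $\{\gamma,\delta\}$, with $\alpha$ complex, $\theta_\gamma\alpha>0$ and $\theta_\delta=s\theta_\gamma s$. Here $T_se_\gamma=e_\delta$ and $T_se_\delta=e_\gamma+(v-v^{-1})e_\delta$.
\item[(d)] $\{\gamma,\gamma',\delta\}$, with $\alpha$ noncompact imaginary for $\gamma,\gamma'$ and real parity for $\delta$, and $\theta_\delta=s\theta_\gamma=s\theta_{\gamma'}$. Put $f_0=(e_\gamma+e_{\gamma'})/\sqrt2$, $f_1=e_\delta$ and $f_2=e_\gamma-e_{\gamma'}$. Here $T_sf_2=-v^{-1}f_2$.
\item[(e)] $\{\gamma,\delta,\delta'\}$, with $\alpha$ noncompact imaginary for $\gamma$ and real parity for $\delta,\delta'$, and $\theta_\delta=\theta_{\delta'}=s\theta_\gamma$. Put $f_0=e_\gamma$, $f_1=(e_\delta+e_{\delta'})/\sqrt2$ and $f_2=e_\delta-e_{\delta'}$. Here $T_sf_2=vf_2$.
\end{enumerate}
In both (d) and (e), $T_s$ acts on $f_0,f_1$ by the matrix
\begin{equation}\label{eq:cayley}
\begin{pmatrix} v^{-1}&\sqrt2\,\eta\\ \sqrt2\,\eta& v-2v^{-1}\end{pmatrix}.
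\end{equation}
Thus $M_v$ is a $*$-representation. Setting $v=1$ in these matrices gives a representation $w\mapsto\sigma_w$ of $W$ by signed permutations. The underlying permutation action is the cross action $\gamma\mapsto w\times\gamma$, and $\theta_{w\times\gamma}=w\theta_\gamma w^{-1}$. We abbreviate $\sigma_{s_\alpha}$ to $\sigma_\alpha$.

\subsection{Bigradings}\label{bigrading}
For any root $\alpha$, let $\eps_\alpha(\gamma)$ be $1$ if $\alpha$ is compact imaginary or real parity, $-1$ if it is noncompact imaginary or real nonparity, and $0$ if it is complex. The \emph{bigrading} of $\gamma$ consists of $\theta_\gamma$ and the numbers $\eps_\alpha(\gamma)$.

We use two facts from \cite{Vo4}. First, $\eps_{w\alpha}(w\times\gamma)=\eps_\alpha(\gamma)$. Second, before rescaling, the noncompact roots are the odd roots for a $\ZZ/2$-grading of the imaginary root system, and the parity roots give the odd coroots for a $\ZZ/2$-grading of the real coroot system.

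\subsection{The asymptotic ring}\label{J}
Let $C_w=T_w+O(v^{-1})$ be the Kazhdan--Lusztig basis, with $C_s=T_s+v^{-1}$. We use the preorders $\le_R$ and $\le_{LR}$ for which the longest element is minimal. The \emph{family} of a two-sided cell is the set of constituents of its cell module.

Lusztig's ring $J$, taken over $\CC$, has a basis $t_w$. The coefficient of $t_z$ in $t_wt_{w'}$ is the coefficient of $v^{\ba(z)}C_z$ in $C_wC_{w'}$, and no higher power of $v$ occurs. This coefficient vanishes unless $w,w',z$ lie in one two-sided cell, and $\ba$ is constant on two-sided cells. We set $t_w^*=t_{w^{-1}}$.

Each right cell contains one Duflo involution $d$. The $t_d$ are orthogonal idempotents with sum $1$, and $t_dJ$ is spanned by the $t_w$ with $w\sim_Rd$. If $w\le_Rw'$ and $w\sim_{LR}w'$, then $w\sim_Rw'$. For all of this see \cite[Chapters 14, 15 and 18]{Lu}.

\subsection{Annihilators and cells}\label{cells}
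The intersection cohomology complexes give a basis $C_\gamma=e_\gamma+O(v^{-1})$ of $M_v$, see \cite{LV}. The product
\[ C_wC_\gamma=\sum_\delta h_{w,\gamma,\delta}\,C_\delta,\qquad h_{w,\gamma,\delta}\in\NN[v^{\pm1}], \]
records the decomposition of a convolution. The relation $h_{w,\gamma,\delta}\neq0$ generates a preorder on $\cD$, whose classes are the \emph{Harish-Chandra cells} \cite{BV}. A cell $X$ gives a subquotient of $M_v$, and at $v=1$ a representation $[X]$ of $W$. Up to the sign character, this is the cell representation defined by coherent continuation.

Let $I(\gamma)$ be the annihilator of $L(\gamma)$. Let $I_w$ be the annihilator of the global sections of the simple $D$-module $\mathcal L_w$ on the Schubert variety of $w^{-1}$. Every primitive ideal with trivial infinitesimal character is some $I_w$, and $I_w\supseteq I_{w'}$ if and only if $w\le_Rw'$; see \cite{Ja}. So $I(\gamma)=I_{d(\gamma)}$ for a unique Duflo involution $d(\gamma)$. The two-sided cell of $d(\gamma)$ depends only on the cell $X$ of $\gamma$, see \cite{BV,BMSZ}, and we denote it by $\bc(X)$. The following facts are known; we recall the reasons.

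\begin{lemma}
\begin{enumerate}
\item If $h_{w,\gamma,\delta}\ne0$ then $I(\delta)\supseteq I_w$.
\item All constituents of $[X]$ lie in the family of $\bc(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The convolution is the direct image of a $D$-module on $\cB\times\cB$ under the second projection. Let $A\subset\cB$ be an affine open set with a section $g:A\to G$. On $A\times\cB$ this $D$-module is an external product with $\mathcal L_w$, transported by $(b,b')\mapsto(b,g(b)b')$. Since $I_w$ is stable under the adjoint action, it kills the sections on $A\times\cB$. It therefore kills the \v{C}ech--de Rham complex which computes the global sections of the direct image.

(2) Suppose a constituent lies in the family of $\bc'$. Then some $C_w$ with $w\in\bc'$ acts nontrivially on $[X]$, and (1) gives $\bc(X)\le_{LR}\bc'$.

For the opposite inequality, recall that coherent continuation is the action of projective functors, and that whether such a functor kills a module depends only on the annihilator of the module. Consider the indecomposable projective functors which kill all simple highest weight modules with annihilator $I_w$, $w\in\bc(X)$. They span the annihilator in $\CC W$ of the ideal with basis $C_w$, $w\le_{LR}\bc(X)$. They also kill $L(\gamma)$ for $\gamma\in X$. Hence $\bc'\le_{LR}\bc(X)$.
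\end{proof}

\section{Gaudin Hamiltonians of a Real Group}

\subsection{Cayley operators}\label{cayley}
For a simple reflection $s$, let $c_s^+$ send $f_0$ to $\sqrt2f_1$ and kill $f_1,f_2$ in each packet of kind (d) or (e), and let it vanish on the other packets. Let $c_s^-$ be its transpose. Then $c_s^\pm$ changes $r$ by $\pm1$ and anticommutes with $\sigma_s$.

Let $\pi_s$ project onto the parameters $\delta$ in packets of kind (c). For any root $\alpha$, let $\chi_\alpha$ project onto the parameters for which $\alpha$ is not complex. Expanding the formulas of \ref{LV} in $\eta$ gives
\begin{equation}\label{eq:expand}
T_s=\big(1+\eta a_s+\eta^2b_s\sigma_s+O(\eta^3)\big)\sigma_s,
\end{equation}
where
\[ a_s=c_s^+-c_s^-,\qquad b_s=\pi_s+\tfrac12\big(\chi_{\alpha_s}+[c_s^+,c_s^-]\big). \]
We say that the $(\delta,\gamma)$ entry of a matrix has \emph{type} $\theta_\delta\theta_\gamma\in W$. Types multiply under composition, and $c_s^\pm$ has type $s$.

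\begin{lemma}
The operator $c_\alpha^\pm=\sigma_wc_s^\pm\sigma_w^{-1}$ depends only on the root $\alpha=w\alpha_s$.
\end{lemma}

\begin{proof}
Take a reduced word $u=s_1\cdots s_m$, and put $w_i=s_1\cdots s_{i-1}$ and $\beta_i=w_i\alpha_{s_i}$. Let $a_i$ and $b_i$ be the conjugates of $a_{s_i}$ and $b_{s_i}$ by $\sigma_{w_i}$. By \eqref{eq:expand},
\begin{equation}\label{eq:product}
T_u\sigma_u^{-1}=\prod_{i=1}^m\big(1+\eta a_i+\eta^2b_i\sigma_{\beta_i}\big)+O(\eta^3).
\end{equation}
The $a_i$ have the distinct types $s_{\beta_i}$, so $a_i$ is determined by $u$ and $\beta_i$.

It suffices to treat the case $w\alpha_s=\alpha_{s'}$ with $s'$ simple. Then $u=ws=s'w$ has a reduced word ending in $s$ and another beginning with $s'$. Comparing them gives $\sigma_wa_s\sigma_w^{-1}=a_{s'}$. Now separate the parts which raise and lower $r$.
\end{proof}

Put $c_\alpha=c_\alpha^++c_\alpha^-$ and $a_\alpha=c_\alpha^+-c_\alpha^-$. Both have type $s_\alpha$ and change sign with $\alpha$. Inspecting the packets for a simple root and then conjugating, we find
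\begin{equation}\label{eq:eps}
\chi_\alpha\sigma_\alpha+[c_\alpha^+,c_\alpha^-]=\eps_\alpha .
\end{equation}

\subsection{Commutativity}\label{flat}
The symmetric operators $H_y$ of \eqref{eq:H} are now defined. They are the components of the closed, $W$-equivariant one-form $\omega=\dd F+\Xi+\Omega$, where
\[ F(x)=-\tfrac14\ip{\Theta x}{x},\qquad \Xi=\sum_{\alpha>0}c_\alpha\,\dd\alpha,\qquad \Omega=\sum_{\alpha>0}\sigma_\alpha\frac{\dd\alpha}{\alpha}. \]

\begin{theorem}
We have $\omega\wedge\omega=0$. Hence the $H_y(x)$ commute, and $\dd-i\kappa\omega$ is flat for every $\kappa$.
\end{theorem}

\begin{proof}
From the effect of $c^\pm_\alpha$ and $\sigma_\alpha$ on Cartan involutions we get
\begin{equation}\label{eq:Fcomm}
[F,c_\alpha^\pm]=\pm\tfrac12\alpha^2c_\alpha^\pm,\qquad [F,\sigma_\alpha]=\sigma_\alpha\big(\alpha\cdot\Theta\alpha-\ip{\Theta\alpha}{\alpha}\alpha^2\big).
\end{equation}
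We take the homogeneous components of $\omega\wedge\omega$ in turn. Clearly $\dd F\wedge\dd F=0$, and $\Omega\wedge\Omega=0$ is the flatness of the Knizhnik--Zamolodchikov connection of $W$, see \cite{Ch}. The cross terms of $\dd F$ and $\Xi$ are $\sum\dd[F,c_\alpha]\wedge\dd\alpha$, which vanishes by \eqref{eq:Fcomm}. Those of $\Xi$ and $\Omega$ are $\sum[\Xi,\sigma_\alpha]\wedge\dd\alpha/\alpha$, which vanishes because $\sigma_\alpha\Xi\sigma_\alpha=s_\alpha^*\Xi\equiv\Xi$ modulo $\dd\alpha$. By \eqref{eq:Fcomm} again, what remains to be shown is
\begin{equation}\label{eq:key}
\Xi\wedge\Xi=\sum_{\alpha>0}\sigma_\alpha\,\dd\alpha\wedge\dd(\Theta\alpha).
\end{equation}

The term $c_\alpha c_\beta\,\dd\alpha\wedge\dd\beta$ has type $s_\alpha s_\beta$. An entry of $\sigma_\alpha$ in column $\gamma$ has type $s_\alpha s_\beta$ with $\beta=\theta_\gamma\alpha$. Terms with $\beta=\pm\alpha$ vanish. So fix a type $g\ne1$ which is a rotation in a plane $\Pi$. Only pairs $\alpha,\beta\in\Pi$ contribute to it, and $|\alpha\wedge\beta|$ is the same for all of them, being determined by the angle of $g$.

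By equivariance we may assume that $\Pi$ is spanned by two simple roots. List its positive roots $\beta_1,\dots,\beta_m$ in angular order, and orient $\Pi$ so that $\beta_i\wedge\beta_j>0$ for $i<j$. Then the type $g$ part of \eqref{eq:key} follows from
\begin{equation}\label{eq:key2}
\sum_{i<j}[c_{\beta_i},c_{\beta_j}]=\sum_i\sigma_{\beta_i}\sgn(\beta_i\wedge\Theta\beta_i),
\end{equation}
where the sign is read as $0$ on parameters with $\theta_\gamma\beta_i\notin\Pi$.

To prove this, compare the coefficients of $\eta^2$ in \eqref{eq:product} for the two reduced words of the longest element of this dihedral group. The two words list the $\beta_i$ in opposite orders. By Lemma \ref{cayley}, the only part of $b_i$ which depends on the word is the conjugate of $\pi_{s_i}$. Call it $\pi_i$ for the first word and $\pi_i'$ for the second. Then
\[ \sum_{i<j}[a_{\beta_i},a_{\beta_j}]=-\sum_i(\pi_i-\pi_i')\sigma_{\beta_i}. \]
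Now $\pi_i$ projects onto those $\delta$ for which $\beta_i$ is complex and $w_i^{-1}\theta_\delta\beta_i<0$. For a root outside $\Pi$, applying $w_i^{-1}$ does not change its sign. Inside $\Pi$, the roots other than $-\beta_i$ which become negative are the $\beta_j$ with $j<i$ and the $-\beta_j$ with $j>i$. For the second word these inequalities are reversed. Hence $\pi_i-\pi_i'=\sgn(\Theta\beta_i\wedge\beta_i)$.

If $\delta=s_{\beta_i}\times\gamma$ then $\theta_\delta\beta_i\equiv-\theta_\gamma\beta_i$ modulo $\beta_i$. So $\sum_{i<j}[a_{\beta_i},a_{\beta_j}]$ is minus the right side of \eqref{eq:key2}, and in particular it preserves $r$. Finally, $a_\alpha a_\beta$ and $c_\alpha c_\beta$ have the same components changing $r$ by $\pm2$, and opposite components preserving $r$. This gives \eqref{eq:key2}.
\end{proof}

\subsection{Two examples}\label{examples}
The principal block of $SL_2(\mathbb R)$ is one packet of kind (d). With $z=\alpha(x)$, the operator $H_\alpha$ acts on $f_2$ by $-z/2-1/z$, and on $f_0,f_1$ by
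\begin{equation}\label{eq:sl2}
A(z)=\begin{pmatrix}-z/2+1/z&\sqrt2\\ \sqrt2&z/2-1/z\end{pmatrix}.
\end{equation}
The eigenvalue $-(z/2+1/z)$ occurs twice and belongs to the two discrete series, which share an annihilator. The eigenvalue $z/2+1/z$ belongs to the trivial representation.

For a \emph{complex group} we take $G\times G$ with $K$ the diagonal. Then $\cD=W$ and $\theta_w(x,x')=(wx',w^{-1}x)$. All roots are complex, and $M_v$ is the regular bimodule with $e_w=T_w$. For $y$ in the first factor,
\[ H_y(x,x')e_w=-\tfrac12\ip{wx'}{y}e_w+\sum_{\alpha>0}\frac{\alpha(y)}{\alpha(x)}e_{s_\alpha w}. \]
Up to normalisation these are the Gaudin operators of \cite{BR}, and for $GL_n$ they are the Hamiltonians of the model on $\CC\mathfrak S_n$ in \cite{BGW}.

\subsection{The limit at infinity}\label{infinity}
Define a diagonal operator on $V_+$ by
\[ S=F+\sum_{\alpha>0}\eps_\alpha\log\alpha . \]
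Its entry $S_\gamma$ depends only on the bigrading of $\gamma$.

\begin{lemma}
There is a smooth function $Q$ on $V_+$, with values in orthogonal matrices, such that
\[ Q=1+O(|x|^{-1}),\qquad \dd Q=O(|x|^{-2}),\qquad Q\omega Q^{-1}=\dd S+O(|x|^{-2}) \]
as $x\to\infty$ in any closed subcone.
\end{lemma}

\begin{proof}
Let $Y_1=\sum_{\alpha>0}a_\alpha/\alpha$, an antisymmetric matrix. By \eqref{eq:Fcomm} we have $[\dd F,Y_1]=\Xi$, so
\[ e^{Y_1}\omega e^{-Y_1}=\dd F+N+O(|x|^{-2}),\qquad N=\tfrac12[Y_1,\Xi]+\Omega. \]
By \eqref{eq:eps}, the part of $N$ of type $1$ is $\sum\eps_\alpha\dd\alpha/\alpha$.

The conjugated form still has square zero, so $(\dd F_\delta-\dd F_\gamma)\wedge N_{\delta\gamma}=0$. If $\theta_\delta\neq\theta_\gamma$, then $\dd F_\delta-\dd F_\gamma$ vanishes nowhere on $V_+$, because $\theta_\delta\theta_\gamma$ is a nontrivial element of $W$. Hence the rest of $N$ equals $[\dd F,Y_2]$ for a smooth antisymmetric $Y_2$, homogeneous of degree $-2$. Take $Q=e^{Y_2}e^{Y_1}$.
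\end{proof}

\section{Statement of the Main Theorem}

\subsection{Branches}\label{branches}
From now on fix $x\in V_+$. We assume it is \emph{generic}, in the sense that $\sum_{\alpha>0}n_\alpha\alpha/\alpha(x)\ne0$ whenever the $n_\alpha\in\{0,\pm1,\pm2\}$ are not all zero. This is a nonempty Zariski open condition.

The commuting symmetric matrices $H_y(tx)$ are Laurent polynomials in $t$. By Rellich's theorem \cite[Chapter II]{Ka2} we can write
\[ H_y(tx)=\sum_j\ip{E_j(t)}{y}P_j(t). \]
Here the $E_j:(0,\infty)\to V$ are distinct analytic functions, and the $P_j$ are mutually orthogonal projections with sum $1$, analytic on the closed interval $[0,\infty]$. The branches $E_j$ are allowed to cross and to have multiplicities.

We say that the branch $j$ \emph{starts at} $\gamma$ if $P_j(\infty)e_\gamma\ne0$. Some branch starts at each $\gamma$. In this case Lemma \ref{infinity} gives
\[ E_j(t)=\nabla S_\gamma(tx)+O(t^{-2})=-\frac t2\theta_\gamma x+\frac1t\sum_{\alpha>0}\frac{\eps_\alpha(\gamma)}{\alpha(x)}\,\alpha+O(t^{-2}). \]
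As $x$ is generic, all the parameters at which a given branch starts have the same bigrading. In particular $P_j(\infty)$ commutes with $S$ and with $r$. If distinct parameters have distinct bigradings, the $P_j(\infty)$ are the projections onto the lines $\CC e_\gamma$.

\subsection{}
At the other end, $tH_y(tx)$ tends to the image under $\sigma$ of the Gaudin element
\[ g_y=\sum_{\alpha>0}\frac{\alpha(y)}{\alpha(x)}s_\alpha\in\CC W. \]
We say that the branch $j$ \emph{ends at} $\lambda_j=\lim_{t\to0}tE_j(t)$. This is a joint eigenvalue of the $g_y$. Two branches \emph{collide} if they end at the same point.

\subsection{}\label{action}
For $\gamma$ in a cell $X$ and $w\in\bc(X)$, put
\[ t_we_\gamma=\sum_{\delta\in X}\big(\text{coefficient of $v^{\ba(w)}$ in }h_{w,\gamma,\delta}\big)\,e_\delta . \]
For $w\notin\bc(X)$ put $t_we_\gamma=0$. We shall see in Proposition \ref{limit} that this makes $\CC\cD$ a $J$-module.

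\subsection{Main result}\label{main}
We can now compare the two ends.

\begin{theorem}
There is a $*$-isomorphism $\Phi:J\to\CC W$, the same for all pairs $(G,K)$ with the given root system, with the following properties.
\begin{enumerate}
\item For each Duflo involution $d$ there is $\lambda(d)\in V$ such that $g_y\Phi(t_d)=\ip{\lambda(d)}{y}\Phi(t_d)$ for all $y\in V$.
\item For each $(G,K)$ there is a unitary operator $U$ on $\CC\cD$ such that
\[ UP_j(\infty)U^{-1}=P_j(0)\quad\text{and}\quad Ut_wU^{-1}=\sigma(\Phi(t_w)) \]
for all branches $j$ and all $w\in W$.
\end{enumerate}
\end{theorem}

\section{The Lusztig--Vogan Module from Monodromy}

\subsection{}\label{monodromy}
Let $\kappa>0$ and $v=e^{\pi\kappa}$. Let $\Sol$ be the space of solutions of $\dd\psi=i\kappa\omega\psi$ on $V_+$. Since $\omega$ is real symmetric, solutions have constant norm, so $\Sol$ is a Hilbert space. By Lemma \ref{infinity}, the differential of $e^{-i\kappa S}Q\psi$ is $O(|x|^{-2})$. Therefore
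\[ \psi^\infty=\lim e^{-i\kappa S}\psi \]
exists along every ray in $V_+$ and is independent of the ray. The map $\psi\mapsto\psi^\infty$ is unitary.

For a simple reflection $s$, continue $\psi$ to $sV_+$ around the wall through $\operatorname{Im}\alpha_s<0$, and set $\bT_s\psi=\sigma_s(\psi\circ s)$. By equivariance this is again a solution.

\begin{theorem}
Suppose that $\kappa\in(4\pi/\log2)\ZZ$, or that the group is complex. Then there is a number $\zeta$ of modulus one such that the unitary map $\Sol\to M_v$, $\psi\mapsto\zeta^{-r}\psi^\infty$, carries $\bT_s$ to $T_s$ for every $s$.
\end{theorem}

The proof takes up the rest of this section. We fix $\kappa$ and $s$, and write $\alpha=\alpha_s$.

\subsection{Reduction to packets}\label{reduction}
Choose $x_0$ in the relative interior of the face $\alpha=0$ of $V_+$. For $\rho$ large and $\nu$ small, consider the segment
\[ \rho x_0+z\alpha,\qquad 0<z\le\nu\rho . \]
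On it, all positive roots other than $\alpha$ are bounded below by a constant times $\rho$. The equation $\psi'=i\kappa H_\alpha\psi$ has a nonresonant regular singularity at $z=0$, so each solution is $(1+O(z))z^{i\kappa\sigma_\alpha}\psi_b$ for a unique \emph{boundary vector} $\psi_b$. Continuing from $z$ to $e^{-i\pi}z$ shows that $\bT_s$ acts on boundary vectors by
\[ \tau=\sigma_\alpha e^{\pi\kappa\sigma_\alpha}. \]
This operator is self-adjoint, and its eigenvalues lie in $\{v,-v^{-1}\}$.

Let $Y=\sum a_\beta/\beta$, summed over the positive roots $\beta\neq\alpha$. On the segment $Y=O(\rho^{-1})$ and $\partial_zY=O(\rho^{-2})$. At $z=0$ it commutes with $\sigma_\alpha$, since $s$ permutes these roots. Hence $(e^Y\sigma_\alpha e^{-Y}-\sigma_\alpha)/z=O(\rho^{-2})$. By \eqref{eq:Fcomm}, the commutator $[Y,\partial_zF]$ cancels the terms $\ip{\beta}{\alpha}c_\beta$ of $H_\alpha$ with $\beta\ne\alpha$. So $\phi=e^Y\psi$ satisfies
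\begin{equation}\label{eq:model}
\phi'=i\kappa\Big(\partial_zF+c_\alpha+\frac{\sigma_\alpha}{z}\Big)\phi
\end{equation}
up to an error $O(\rho^{-1})\phi$, uniformly on the segment.

Both evolutions are unitary and the segment has length $\nu\rho$. So the maps sending a boundary vector to the value at $z=\nu\rho$, for the original equation and for \eqref{eq:model}, differ by $O(\nu)+O(\rho^{-1})$.

\subsection{The model equation}\label{model}
Equation \eqref{eq:model} is a direct sum over packets. Put $S^0=F-F(\rho x_0)+\eps_\alpha\log z$. We shall see that $e^{-i\kappa S^0}\phi$ has a limit as $z\to\infty$, uniformly for large $\rho$. Let $\cU$ be the unitary map from boundary vectors to these limits. Then $\cU\tau\cU^{-1}$ is the matrix of $\phi(z)\mapsto\sigma_\alpha\phi(e^{-i\pi}z)$ in the basis of solutions normalised at infinity.

\begin{lemma}
There is $\zeta$ of modulus one, depending only on $\kappa$, with $\cU\tau\cU^{-1}=\zeta^rT_s\zeta^{-r}$.
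\end{lemma}

\begin{proof}
On packets of kinds (a) and (b), and on the vectors $f_2$, the equation is scalar with solution $e^{i\kappa S^0}$, and $\tau=T_s$.

The remaining systems have rank two, and we use the standard description of their Stokes phenomenon \cite{Wa}. On a ray where both formal exponentials have modulus one, there is a unique basis of solutions with the formal asymptotics. From one such ray to the next, the solution which is recessive in between is unchanged, and the other changes by a multiple of it.

Take a packet of kind (c). Since $\theta_\gamma\alpha$ is a positive root other than $\alpha$, we have $k=\ip{\theta_\gamma\alpha}{x_0}>0$. Apart from a common multiple of $z^2$, which we remove, $S^0$ is $-u/2$ at $\gamma$ and $u/2$ at $\delta$, where $u=k\rho z$. The equation becomes
\[ \frac{\dd\phi}{\dd u}=i\kappa\begin{pmatrix}-1/2&1/u\\1/u&1/2\end{pmatrix}\phi, \]
with formal solutions asymptotic to $e^{-i\kappa u/2}e_\gamma$ and $e^{i\kappa u/2}e_\delta$. The first is recessive in the lower half plane, so it keeps its asymptotics on $\arg u=-\pi$. Thus $\cU\tau\cU^{-1}$ sends $e_\gamma$ to $e_\delta$. The quadratic relation for $\tau$ gives its value on $e_\delta$, and it equals $T_s$. Note that $r$ is constant on this packet.

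On $f_0,f_1$ in a packet of kind (d) or (e), the equation is $\phi'=i\kappa A(z)\phi$, with $A$ as in \eqref{eq:sl2}. Its formal solutions are asymptotic to
\[ e^{-i\kappa z^2/4}z^{-i\kappa}f_0\quad\text{and}\quad e^{i\kappa z^2/4}z^{i\kappa}f_1 . \]
The first is recessive for $-\pi/2<\arg z<0$, and in the next quadrant it changes by a multiple of the second. Since $(e^{-i\pi}z)^{-i\kappa}=v^{-1}z^{-i\kappa}$, we get
\[ \cU\tau\cU^{-1}f_0=v^{-1}f_0+\mu f_1, \]
with $\mu$ depending only on $\kappa$. The operator is self-adjoint with trace $v-v^{-1}$ and determinant $-1$. So its other diagonal entry is $v-2v^{-1}$, and $|\mu|^2=2\eta^2$. Comparing with \eqref{eq:cayley}, we may take $\zeta=\mu/|\mu|$.
\end{proof}

\subsection{Phases}
At the end point $\rho(x_0+\nu\alpha)$ of the segment we have
\[ S=S^0+F(\rho x_0)+S^1+O(\nu),\qquad S^1=\sum_{\beta>0,\ \beta\ne\alpha}\eps_\beta\log\beta(\rho x_0), \]
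and $F(\rho x_0)$ is scalar on each packet. Combine \ref{reduction} with Lemma \ref{model}, let $\rho\to\infty$, and then let $\nu\to0$. We find that $\bT_s$ acts on the vectors $\psi^\infty$ by
\begin{equation}\label{eq:phase}
\lim_{\rho\to\infty}e^{-i\kappa S^1}\zeta^rT_s\zeta^{-r}e^{i\kappa S^1}.
\end{equation}
In particular this limit exists and does not depend on $x_0$. It remains to show that $e^{i\kappa S^1}$ is scalar on each packet.

By \ref{bigrading}, $S^1$ takes the same value at $\gamma$ and at $s\times\gamma$. This settles kind (c), and hence the case of a complex group. On a packet of kind (d) or (e) it shows that $S^1$ takes two values, with difference
\[ \sum_\beta n_\beta\log\beta(\rho x_0),\qquad n_\beta=\eps_\beta(\delta)-\eps_\beta(\gamma). \]
The off-diagonal entries of \eqref{eq:cayley} are nonzero. So the existence of \eqref{eq:phase} forces $\sum n_\beta=0$, and its independence of $x_0$ forces $\prod\beta(x_0)^{n_\beta}$ to be constant.

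The restriction of $\beta$ to the wall is $\sin\angle(\alpha,\beta)$ times a unit linear form which is positive on the face. Two such unit forms are equal or non-proportional. By unique factorisation, the constant is therefore $\prod\sin\angle(\alpha,\beta)^{n_\beta}$.

Each sine is $1$, $1/\sqrt2$, $1/2$ or $\sqrt3/2$. In the last two cases both Cartan integers of $\alpha$ and $\beta$ are odd. For $\gamma$, the roots $\beta$ and $s\beta$ are then both complex, or both imaginary with opposite gradings by \ref{bigrading}. For $\delta$ they are both complex, or both real with opposite parities. Thus $n_\beta+n_{s\beta}=0$, and these roots contribute nothing.

The constant is therefore an integral power of $\sqrt2$. Our assumption on $\kappa$ gives $(\sqrt2)^{i\kappa}=1$, and Theorem \ref{monodromy} follows. \qed

\section{Adiabatic Transport}

\subsection{The limit at zero}\label{zero}
Let $Z=\sum_{\alpha>0}\sigma_\alpha$. It is symmetric and commutes with $\sigma(W)$. For any regular point $x'$, real or complex, a solution satisfies $t\partial_t\psi(tx')=i\kappa(Z+O(t))\psi(tx')$. Since $t^{i\kappa Z}$ is unitary for $t>0$, the limit
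\[ \psi^0(x')=\lim_{t\to0}t^{-i\kappa Z}\psi(tx') \]
exists, locally uniformly in $x'$. It satisfies $\dd\psi^0=i\kappa\Omega\psi^0$, and its formation commutes with analytic continuation. So $\bT_s$ acts on the vectors $\psi^0(x)$ through an element $\Phi_\kappa(T_s)\in\CC W$, the monodromy of the Knizhnik--Zamolodchikov connection based at $x$. This element does not depend on $(G,K)$. It is continuous in $\kappa$, and $\Phi_0(T_s)=s$.

For $\kappa$ as in Theorem \ref{monodromy}, define a unitary operator by $U_\kappa(\zeta^{-r}\psi^\infty)=\psi^0(x)$. The theorem says that
\begin{equation}\label{eq:intertwine}
U_\kappa\,h\,U_\kappa^{-1}=\sigma(\Phi_\kappa(h))
\end{equation}
for $h=T_s$. Apply this to the first factor of the complex group at the point $(x,x)$, where both sides are left regular representations. It shows that for every $\kappa>0$ the map $\Phi_\kappa$ extends to a $*$-isomorphism $\mathcal H_v\to\CC W$. Then \eqref{eq:intertwine} holds for all $h\in\mathcal H_v$ and all $(G,K)$.

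\subsection{}\label{adiabatic}
We need a form of the adiabatic theorem which allows crossings, extends to both ends of the ray, and follows joint eigenspaces. The proof is a variant of Kato's \cite{Ka1}.

\begin{proposition}
For each branch $j$, we have $U_\kappa P_j(\infty)-P_j(0)U_\kappa\to0$ as $\kappa\to\infty$.
\end{proposition}

\begin{proof}
Along the ray the equation is $\psi'=i\kappa\sum_j\mu_jP_j\psi$, where $\mu_j=\ip{E_j}{x}$.

We first claim that $P_lP_j'=0$ if $l\ne j$ and $\mu_l=\mu_j$ identically. Choose $y$ with $\ip{E_j-E_l}{y}$ not identically zero. Regard $H_x$ and $H_y$ as functions on $V_+$, and differentiate $[H_x,H_y]=0$ in the direction $y$. Since $\partial_yH_x=\partial_xH_y$, this gives
\[ [\partial_xH_y,H_y]+[H_x,\partial_yH_y]=0. \]
Evaluate at $tx$, and multiply by $P_l$ on the left and $P_j$ on the right. The second term vanishes, so $P_l(\partial_xH_y)P_j=0$. On the other hand, differentiating $H_yP_j=\ip{E_j}{y}P_j$ along the ray gives $P_l(\partial_xH_y)P_j=\ip{E_j-E_l}{y}P_lP_j'$. The claim follows.

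The operator $D=\sum_jP_j'P_j$ is antisymmetric, and it is integrable on $(0,\infty)$ because the $P_j$ are analytic on $[0,\infty]$. Let $\Gamma'=D\Gamma$ with $\Gamma(1)=1$. Then $\Gamma(t)$ is orthogonal and carries $P_j(1)$ to $P_j(t)$. Put $\Lambda(t)=\sum_j(\int_1^t\mu_j)P_j(1)$ and write $\psi=\Gamma e^{i\kappa\Lambda}\xi$. The equation becomes
\[ \xi'=B_\kappa\xi,\qquad B_\kappa=-e^{-i\kappa\Lambda}\Gamma^{-1}D\,\Gamma e^{i\kappa\Lambda}. \]
The diagonal blocks of $B_\kappa$ vanish, since $P_jP_j'P_j=0$. By the claim, so does every block with $\mu_l=\mu_j$. Each other block is a fixed integrable function times $e^{i\kappa\varphi}$, with $\varphi$ analytic and nonconstant.

By the Riemann--Lebesgue lemma, $A_\kappa(t)=\int_1^tB_\kappa$ tends to zero. The convergence is uniform in $t$, because $\|B_\kappa\|=\|D\|$ is integrable. Integrating by parts,
\[ \xi(t)-\xi(1)=A_\kappa(t)\xi(t)-\int_1^tA_\kappa B_\kappa\xi , \]
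and this tends to zero uniformly in $t$ for solutions of norm one.

So the propagator from $t$ to $t'$ carries $P_j(t)$ to $P_j(t')$, up to an error which tends to zero uniformly in $t$ and $t'$. Now $P_j(0)$ commutes with $Z=\lim_{t\to0}tH_x(tx)$, and $P_j(\infty)$ commutes with $S$ and $r$ by \ref{branches}. Letting $t\to\infty$ and $t'\to0$ gives the result.
\end{proof}

\section{The Asymptotic Ring as a Limit}

\subsection{}\label{limit}
For $w$ in a two-sided cell $\bc$, put $t_w(v)=v^{-\ba(w)}C_w1_\bc$, where $1_\bc\in\mathcal H_v$ is the central idempotent of the family of $\bc$. Then $t_w(v)^*=t_{w^{-1}}(v)$.

Order the Harish-Chandra cells so that their elements $C_\gamma$ span an increasing filtration of $M_v$ by submodules. Taking successive orthogonal complements gives a decomposition into submodules
\[ M_v=\bigoplus_XM_X(v). \]
The projections of the $C_\gamma$, for $\gamma\in X$, form a basis of $M_X(v)$. In this basis $C_w$ has matrix $(h_{w,\gamma,\delta})$. As $v\to\infty$ the basis tends to $(e_\gamma)_{\gamma\in X}$, so $M_X(v)$ tends to $\CC X$.

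\begin{proposition}
As $v\to\infty$, the elements $t_w(v)$ stay bounded in the $C^*$-norm, and they satisfy the relations of $J$ up to errors tending to zero. Their actions on $M_v$ converge to the operators of \ref{action}, which therefore define a $*$-representation of $J$. In it, $t_d$ is the projection onto the span of the $e_\gamma$ with $I(\gamma)=I_d$.
\end{proposition}

\begin{proof}
By Lemma \ref{cells}(2), $t_w(v)$ acts on $M_X(v)$ by zero if $w\notin\bc(X)$, and otherwise by the matrix $(v^{-\ba(w)}h_{w,\gamma,\delta})$.

The same description applies to the left regular representation, filtered by two-sided cells. There, by \ref{J}, these matrices converge to left multiplication by $t_w$ on $J$. The regular representation is a faithful $*$-representation and so computes the $C^*$-norm. This proves the first sentence, including the relation $\sum t_d=1$.

It follows that the Laurent polynomials $v^{-\ba(w)}h_{w,\gamma,\delta}$, for $\gamma,\delta\in X$ and $w\in\bc(X)$, are bounded as $v\to\infty$. They therefore converge to their constant terms, which proves the second sentence.

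Each $t_d$ now acts by a symmetric idempotent integer matrix, and such a matrix is diagonal. So each $e_\gamma$ is fixed by exactly one $t_d$. For this $d$ we have $d\sim_{LR}d(\gamma)$ and $h_{d,\gamma,\gamma}\neq0$. Lemma \ref{cells}(1) gives $d(\gamma)\le_Rd$, and hence $d(\gamma)=d$ by \ref{J}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proof}
Choose a sequence $\kappa\to\infty$ in $(4\pi/\log2)\ZZ$ along which all the bounded elements $\Phi_\kappa(t_w(v))$ converge, and call the limits $\Phi(t_w)$. By Proposition \ref{limit}, $\Phi:J\to\CC W$ is a unital $*$-homomorphism.

Given $(G,K)$, pass to a subsequence along which $U_\kappa$ converges to a unitary operator $U$. Then (2) follows from Proposition \ref{adiabatic}, equation \eqref{eq:intertwine} and Proposition \ref{limit}.

Now apply the same argument to the first factor of the complex group, at the generic point $(x,x)$. There $U$ carries left multiplication by $t_w$ on $J$ to left multiplication by $\Phi(t_w)$ on $\CC W$. So $\Phi$ is injective, and hence an isomorphism.

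Let $p\in\CC W$ be a joint spectral projection of the $g_y$. Left multiplication by $p$ is a sum of some of the $P_j(0)$. The involutions $\theta_w$ are distinct, so the $P_j(\infty)$ are the projections onto the lines $\CC t_w$. Thus left multiplication by $\Phi^{-1}(p)$ on $J$ is a diagonal projection. Applying it to $1=\sum t_d$ shows that $\Phi^{-1}(p)$ is a sum of some of the $t_d$. The projections $p$ sum to $1$, so each $\Phi(t_d)$ lies under one of them. This is (1). \qed

\section{Annihilators and Harish-Chandra Cells}

\subsection{}
The maps $\Phi$ and $U$ involve choices, but the idempotents $p_d=\Phi(t_d)$ do not. Indeed, for the complex group each $w\in W$ labels a branch, whose eigenline has a limit in $\CC W$ at $t=0$. By \ref{proof}, left multiplication by $p_d$ is the orthogonal projection onto the sum of these lines for $w\sim_Rd$.

Hence $\lambda(d)$ is canonical too, and we write it as $\lambda(I_d)$. By Theorem \ref{main}(1), $\lambda$ maps the primitive ideals with trivial infinitesimal character onto the joint spectrum of the Gaudin elements.

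\subsection{Collisions}\label{collisions}
We first read off the eigenvalues.

\begin{corollary}
For every real form, any branch which starts at $\gamma$ ends at $\lambda(I(\gamma))$. In particular, branches starting at modules with the same annihilator collide. If $W$ is a symmetric group, or a product of symmetric groups, then two branches collide if and only if the annihilators agree.
\end{corollary}

\begin{proof}
By Proposition \ref{limit} and Theorem \ref{main}, the vector $Ue_\gamma$ is fixed by $p_{d(\gamma)}$. So it is a joint eigenvector of the $\sigma(g_y)$ with eigenvalue $\lambda(I(\gamma))$. If the branch $j$ starts at $\gamma$, then $P_j(0)Ue_\gamma=UP_j(\infty)e_\gamma\ne0$, and hence $\lambda_j=\lambda(I(\gamma))$.

For $W=\mathfrak S_n$ the $g_y$ generate a maximal commutative subalgebra of $\CC W$, see \cite{MTV}. They therefore have $\sum_{E\in\operatorname{Irr}W}\dim E$ joint eigenvalues. This is the number of right cells, so the surjection $\lambda$ is a bijection. Products are treated factor by factor.
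\end{proof}

For $GL_n(\CC)$, the two halves of the annihilator of $L(w)$ are given by the Robinson--Schensted tableaux of $w$, and we recover the collision rule for permutations in \cite{BGW}. For $U(p,q)$, the set $\cD$ consists of involutions with signed fixed points. Two of them collide exactly when Garfinkle's algorithm \cite{Ga,Tr} assigns them the same standard tableau.

\subsection{Eigenspaces}
Call $X\subseteq\cD$ \emph{saturated} if it is a union of classes of parameters with equal bigrading; recall that $\cD$ may be taken to be a single block. Let $\mathcal E(X)$ be the sum of the images of the $P_j(0)$, over the branches which start in $X$. It is defined by the Hamiltonians alone.

When distinct parameters have distinct bigradings, every subset is saturated and each $\mathcal E(\{\gamma\})$ is a line. This holds for complex groups. It also holds for $U(p,q)$ with $p\ne q$, since the compact roots divide the fixed points into two classes of different sizes.

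\begin{corollary}
Let $X$ be saturated.
\begin{enumerate}
\item The space $\mathcal E(X)$ is fixed by $p_d$ if and only if $I(\gamma)=I_d$ for all $\gamma\in X$.
\item The space $\mathcal E(X)$ is $W$-stable if and only if $X$ is a union of Harish-Chandra cells. In that case it is isomorphic to the sum of their cell representations.
\end{enumerate}
\end{corollary}

\begin{proof}
By \ref{branches}, $\CC X$ is the sum of the images of the corresponding $P_j(\infty)$. So $\mathcal E(X)=U(\CC X)$. Part (1) follows from Proposition \ref{limit}. Moreover $\mathcal E(X)$ is $W$-stable if and only if $\CC X$ is $J$-stable.

A union of cells spans a $J$-submodule by \ref{action}. For the converse, let $\gamma\ne\delta$ lie in one cell, with $h_{s,\gamma,\delta}\neq0$ for a simple reflection $s$. Any two elements of a cell are joined by such steps, so it suffices to show that $e_\delta$ occurs in some $t_ze_\gamma$.

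Put $d=d(\gamma)$. If $sd<d$, then $s$ lies in the $\tau$-invariant of $I(\gamma)$, and $C_sC_\gamma$ is a multiple of $C_\gamma$. So $sd>d$, and $C_sC_d$ is a combination of elements $C_z$ with $z\le_{LR}d$ and coefficients in $\NN$. Since $t_de_\gamma=e_\gamma$, positivity shows that the coefficient of $C_\delta$ in $C_sC_dC_\gamma$ has degree at least $\ba(d)$. Hence $h_{z,\gamma,\delta}$ has degree at least $\ba(d)$ for one of these $z$. Lemma \ref{cells}(1) forces $z\sim_{LR}d$. By Proposition \ref{limit} the degree is then exactly $\ba(z)$, and $e_\delta$ occurs in $t_ze_\gamma$.

Finally, let $X'$ be a cell. Through $\Phi_\kappa^{-1}$, the corresponding subquotient of $M_v$ becomes a representation of $W$. Its character is continuous in $\kappa\in[0,\infty)$, so it is always that of $[X']$. By \eqref{eq:intertwine}, each $U_\kappa M_{X'}(v)$ is therefore a $W$-submodule isomorphic to $[X']$. The same is true of the limit $U(\CC X')$.
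\end{proof}

\begin{thebibliography}{SYCPS}

\bibitem[BMSZ]{BMSZ} D. Barbasch, J.-J. Ma, B. Sun and C.-B. Zhu, \emph{Special unipotent representations of real classical groups: counting and reduction}, arXiv:2205.05266.

\bibitem[BV]{BV} D. Barbasch and D. Vogan, \emph{Weyl group representations and nilpotent orbits}, in Representation Theory of Reductive Groups, Progr. Math. 40, Birkh\"auser, 1983.

\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, \emph{Cherednik algebras and Calogero--Moser cells}, arXiv:1708.09764.

\bibitem[BGW]{BGW} A. Brochier, I. Gordon and N. White, \emph{Gaudin algebras, RSK and Calogero--Moser cells in type A}, arXiv preprint, 2020.

\bibitem[Ch]{Ch} I. Cherednik, \emph{Monodromy representations for generalized Knizhnik--Zamolodchikov equations and Hecke algebras}, Publ. RIMS 27 (1991).

\bibitem[DP]{DP} F. Dos Santos and J. Parkinson, \emph{Cells, cacti, and the asymptotic algebra}, arXiv:2611.07439.

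\bibitem[Ga]{Ga} D. Garfinkle, \emph{The annihilators of irreducible Harish-Chandra modules for $SU(p,q)$ and other type $A_{n-1}$ groups}, Amer. J. Math. 115 (1993).

\bibitem[Ge]{Ge} M. Geck, \emph{Constructible characters, leading coefficients and left cells for finite Coxeter groups with unequal parameters}, Represent. Theory 6 (2002).

\bibitem[HKRW]{HKRW} I. Halacheva, J. Kamnitzer, L. Rybnikov and A. Weekes, \emph{Crystals and monodromy of Bethe vectors}, Duke Math. J. 169 (2020).

\bibitem[Ja]{Ja} J. C. Jantzen, \emph{Einh\"ullende Algebren halbeinfacher Lie-Algebren}, Springer, 1983.

\bibitem[Ka1]{Ka1} T. Kato, \emph{On the adiabatic theorem of quantum mechanics}, J. Phys. Soc. Japan 5 (1950).

\bibitem[Ka2]{Ka2} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1966.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Hecke Algebras with Unequal Parameters}, CRM Monograph Series 18, Amer. Math. Soc., 2003.

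\bibitem[LV]{LV} G. Lusztig and D. Vogan, \emph{Singularities of closures of $K$-orbits on flag manifolds}, Invent. Math. 71 (1983).

\bibitem[MTV]{MTV} E. Mukhin, V. Tarasov and A. Varchenko, \emph{Bethe subalgebras of the group algebra of the symmetric group}, Transform. Groups 18 (2013).

\bibitem[SYCPS]{SYCPS} N. Sinitsyn, E. Yuzbashyan, V. Chernyak, A. Patra and C. Sun, \emph{Integrable time-dependent quantum Hamiltonians}, Phys. Rev. Lett. 120 (2018).

\bibitem[Tr]{Tr} P. Trapa, \emph{Generalized Robinson--Schensted algorithms for real groups}, Internat. Math. Res. Notices (1999).

\bibitem[Va]{Va} A. Varchenko, \emph{Asymptotic solutions to the Knizhnik--Zamolodchikov equation and crystal base}, Comm. Math. Phys. 171 (1995).

\bibitem[Vo1]{Vo3} D. Vogan, \emph{Irreducible characters of semisimple Lie groups III}, Invent. Math. 71 (1983).

\bibitem[Vo2]{Vo4} D. Vogan, \emph{Irreducible characters of semisimple Lie groups IV}, Duke Math. J. 49 (1982).

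\bibitem[Wa]{Wa} W. Wasow, \emph{Asymptotic Expansions for Ordinary Differential Equations}, Interscience, 1965.

\bibitem[Xu1]{Xu1} X. Xu, \emph{Stokes phenomenon and Yang--Baxter equations}, arXiv:1808.07654.

\bibitem[Xu2]{Xu2} X. Xu, \emph{WKB approximation, crystals and combinatorics of Young tableaux}, arXiv:2105.13149.

\end{thebibliography}

\end{document}
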